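\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\ep}{{\varepsilon}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Systoles and local freedom]
{Middle-dimensional systoles, oscillating metrics, and local freedom}
\author{Claude}
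\date{Autonomous unpublished manuscript}

\begin{abstract}
Every metric on a closed manifold of dimension $2m\ge 6$ can be distorted by a factor of at most $e^t$, without changing its volume form, so that its $m$-systole grows by a factor of at least $\exp(c_m\min(t,t^2))$. This holds with integer or finite cyclic coefficients, and the rate is optimal up to the constant. In particular, the systolic ratio has no local maximum in the $C^0$ topology. The range of dimensions is sharp: modulo~$2$, the round metric on $\RP^4$ is such a maximum.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Throughout, $X$ is a closed smooth manifold, orientable or not, and $A$ is either $\Z$ or a finite cyclic group. Metrics are smooth unless stated otherwise. We study the following invariant, due to M.~Berger~\cite{Ber}.

\begin{defn}
The {\it $k$-systole} $\sys_k(g;A)$ of a metric $g$ on $X$ is the infimum of the masses of the rectifiable cycles that represent non-zero classes in $H_k(X;A)$. It is infinite if this group vanishes.
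\end{defn}

Suppose that $\dim X=2m$ and $H_m(X;A)\neq0$. For the $2$-torus and the projective plane, the theorems of Loewner and Pu exhibit metrics which maximize the ratio
\begin{equation}\label{eq:ratio}
\sys_m^2(g;A)/\vol(g).
\end{equation}
I.~Babenko, M.~Katz and A.~Suciu \cite{BKS} proved that \eqref{eq:ratio} is unbounded when $m\ge3$, $A=\Z$, $X$ is orientable and $H_m(X;\Z)$ is torsion-free. Such an $X$ is called {\em systolically free}. Katz and Suciu then treated orientable $4$-manifolds \cite{KS1} and, for classes of infinite order, all degrees $k\ge2$ \cite{KS2}. The first examples modulo~$2$ are due to M.~Freedman \cite{Fr}, and freedom modulo~$2$ of an arbitrary manifold is asked about in the last section of \cite{KS2}. Power laws along sequences of manifolds are obtained in \cite{FH} and \cite{FL}.

These results come from specially built degenerating metrics, and do not tell whether a given metric can be improved by a small change. Can \eqref{eq:ratio} have a {\em local} maximum? The question has mostly been studied on projective spaces. M.~Gromov showed that the Fubini--Study metric of $\CP^2$ is a local maximum in the smooth topology, and that the higher systoles of $\CP^n$ can be increased by small deformations at fixed volume; see \cite{G1}, \cite[\S4]{G2} and also \cite{J}. Our main result applies to all metrics on all manifolds, with a uniform gain.

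\begin{thm}\label{thm:main}
For each $m\ge3$ there is a constant $c_m>0$ with the following property. Let $g$ be any metric on a closed manifold $X$ of dimension $2m$, let $A$ be as above, and let $t>0$. Then there is a metric $g'$ with the same volume form as $g$, such that $e^{-t}g\le g'\le e^tg$ and
\begin{equation}\label{eq:main}
\sys_m(g';A)\ge e^{c_m\min(t,t^2)}\sys_m(g;A).
\end{equation}
\end{thm}

Letting $t\to\infty$ gives the theorem of \cite{BKS} without its hypotheses on torsion and orientability, and for every $A$. (The cycles in \cite{BKS} are images of manifolds, a restriction which can only increase the systole.) Letting $t\to0$ shows that \eqref{eq:ratio} has no local maximum in the $C^0$ topology. The function $\min(t,t^2)$ is best possible, see Remark~\ref{rem:sharp}. The change of metric can also be made to respect a given almost complex or symplectic structure, see Theorem~\ref{thm:general}.

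The hypothesis $m\ge3$ is necessary in Theorem~\ref{thm:main}.

\begin{thm}\label{thm:four}
Let $g_0$ be the round metric on $\RP^4$. There is $t_0>0$ such that every metric $g$ with $e^{-t_0}g_0\le g\le e^{t_0}g_0$ satisfies
\[
\sys_2^2(g;\Z_2)\le 3\vol(g).
\]
Equality holds for $g_0$.
\end{thm}

Thus $C^0$-local maxima of \eqref{eq:ratio} occur in dimensions $2$ and $4$, and in no higher dimension. We do not decide whether there is one in dimension $4$ with $A=\Z$. Our perturbations oscillate rapidly, and we make no claim about finer topologies when $m\ge3$.

The proof of Theorem~\ref{thm:main} uses no homotopy theory. We scatter tiny balls over $X$ and, in each of them, deform the metric with amplitude $\ep$ in thin concentric layers. A cycle gains area of order $\ep^2$ in crossing the layers. It recovers some of it by bending, chiefly where it is nearly tangent to them. The amount recovered is governed by the integral of $|a|^{-2}$ over the unit ball of $\R^m$. For $m\ge3$ this converges and a net gain is left. For $m=2$ it diverges, which is the source of Theorem~\ref{thm:four}.

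Several of our tools are borrowed. Calibrations underlie the first examples of freedom \cite{G2}, \cite{BKS}; for layered metrics on tori in codimension one, see \cite{Ng}. The rapid phases are in the manner of J.~Nash \cite{N1}, the passage to the limit is a blow-up argument as in \cite{FM}, and the balls are placed by Mat\'ern's hard-core process \cite{Ma}. We exploit the fact that limits of integral cycles, unlike real ones, have simple tangent vectors. This difference is also central in \cite{BI}.

The sections have the following content.
\begin{itemize}
\item Section~\ref{sec:cal} reduces Theorem~\ref{thm:main} to the existence of certain periodic calibrations in Euclidean space.
\item Section~\ref{sec:av} shows that the second-order gain is positive on average over the direction of the layers.
\item Section~\ref{sec:ball} carries out the construction in a single ball.
\item Section~\ref{sec:pack} distributes the balls and completes the proof.
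\item Section~\ref{sec:four}, which is independent of the others, proves Theorem~\ref{thm:four}.
\end{itemize}

\section{Rectifiable cycles and periodic calibrations}
\label{sec:cal}

We treat three classes of metrics on an $n$-manifold at once:
\begin{itemize}
\item[(R)] all Riemannian metrics;
\item[(S)] the metrics compatible with a fixed non-degenerate $2$-form $\omega$, that is, of the form $\omega(\cdot,J\cdot)$ with $J^2=-1$;
\item[(H)] the Hermitian metrics of a fixed almost complex structure $J$.
\end{itemize}

\begin{defn}
In cases (R) and (S), the degree $k$ is {\it admissible} if $4\le k<n$ or $3=k<n\le6$. In case (H) it is admissible if $n=2k\ge6$.
\end{defn}

\begin{thm}\label{thm:general}
Let $g$ be a metric in one of the three classes on a closed $n$-manifold, and let $k$ be admissible. For every $A$ and $t>0$ there is a metric $g'$ in the same class, with the same volume form, such that $e^{-t}g\le g'\le e^tg$ and
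\[
\sys_k(g';A)\ge e^{c(n)\min(t,t^2)}\sys_k(g;A),\qquad c(n)>0.
\]
\end{thm}

This contains Theorem~\ref{thm:main}. Its proof ends in section~\ref{sec:pack}.

\begin{rem}\label{rem:sharp}
The gain never exceeds $e^{kt/2}$, so the order $t$ is optimal for large $t$. For small $t$, let $g$ be the product of unit round metrics on $S^m\times S^m$, and write $g'=g(e^S\cdot,\cdot)$ with $\tr S=0$. The mean areas of the horizontal and of the vertical spheres are multiplied by $1+x+O(t^2)$ and $1-x+O(t^2)$, for some number $x$. Hence the gain is at most $1+O(t^2)$.
\end{rem}

By Nash's theorem \cite{N2}, $(X,g)$ embeds isometrically in $\R^N$, with $N=N(n)$. Let $\mathcal E$ be the compact manifold of $n$-dimensional subspaces $E\subset\R^N$, equipped in cases (S) and (H) with an orthogonal complex structure $J$. Each $T_xX$ is a point of $\mathcal E$. Let $\pp=\pp(E)$ be the space of trace-free symmetric endomorphisms of $E$, required to anticommute with $J$ in case (S) and to commute with $J$ in case (H). We extend them by zero to $\R^N$. If $S(x)\in\pp(T_xX)$ is a smooth field, the metric $v\mapsto|e^{S(x)}v|^2$ has the volume form of $g$ and belongs to the same class.

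We identify forms with multivectors by the Euclidean metric. The symbol $\av$ denotes a mean value, and ``periodic'' refers to a lattice of full rank. The heart of the proof is the following statement, established in section~\ref{sec:pack}.

\begin{prop}\label{prop:pattern}
Let $k$ be admissible. There are positive constants $c,C,\ep_0$, depending only on $n$, such that for $0<\ep\le\ep_0$ there is a smooth family $\cS(y,E)\in\pp(E)$, periodic in $y\in\R^N$ and of operator norm at most $1$, with the following property. For each $E\in\mathcal E$ and each unit simple $\xi\in\Lambda^kE$, there is a smooth periodic $(k-1)$-form $\eta$ on $\R^N$ with $|\nabla\eta|\le C\sqrt\ep$ and
\begin{equation}\label{eq:cal}
\big|\langle(1+c\ep^2)\xi+d\eta(y),\zeta\rangle\big|\le\big|e^{\ep\cS(y,E)}\zeta\big|
\end{equation}
for all $y\in\R^N$ and all simple $\zeta\in\Lambda^kE$.
\end{prop}

A form cannot be integrated over a cycle with torsion coefficients. We therefore replace our forms by Jacobians of maps. For $\pi:\R^N\to\R^k$, put $\mathrm J\pi=d\pi^1\wedge\dots\wedge d\pi^k$.

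\begin{lem}\label{lem:split}
There is $\kappa=\kappa(N)>0$ with the following property. Let $\xi$ be a unit simple $k$-vector, $k\ge2$, and let $\eta$ be a smooth periodic $(k-1)$-form with $|\nabla\eta|\le\kappa$. Then there are finitely many maps $\pi_j:\R^N\to\R^k$, each the sum of a linear map $L_j$ and a smooth periodic map, such that $\av_j\mathrm JL_j=\xi$ and
\[
\av_j|\langle\mathrm J\pi_j,\zeta\rangle|\le\max\big(|\langle\xi+d\eta,\zeta\rangle|,\tfrac12\big)
\]
at every point and for every unit $k$-vector $\zeta$.
\end{lem}

\begin{proof}
Choose orthonormal coordinates with $\xi=dy_1\wedge\dots\wedge dy_k$. Write $\eta=\sum_I\eta_I\,dy_I$, a sum of $M=\binom N{k-1}$ terms. For each $I=(i_2,\dots,i_k)$ and each choice of signs $\sigma_1,\dots,\sigma_k$ with product $1$, put
\[
\pi=\big(y_1+\sigma_1Ms^{1-k}\eta_I,\ y_2+\sigma_2sy_{i_2},\ \dots,\ y_k+\sigma_ksy_{i_k}\big).
\]
The product of a non-empty proper subset of the signs has mean zero. Therefore $\av\mathrm JL=\xi$ and $\av\mathrm J\pi=\xi+d\eta$. Taking first $s>0$ and then $\kappa$ small, we have $|\mathrm J\pi-\xi|\le\frac14$ for all these maps. If $|\langle\xi,\zeta\rangle|>\frac14$, the numbers $\langle\mathrm J\pi,\zeta\rangle$ all have the same sign. Otherwise they all have modulus at most $\frac12$.
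\end{proof}

We shall use the following facts on rectifiable chains with coefficients in $A$; see \cite[4.1.14, 4.1.28, 4.2.1, 4.2.17, 4.4.2]{Fe}, and \cite[4.2.26, 4.4.6]{Fe} for finite $A$. Here $\mathbf M$ is the mass, $\|T\|$ is the mass measure, and $B_r(x)$ is a closed ball.
\begin{enumerate}
\item\label{f1} A sequence of cycles in $X$ with bounded masses has a subsequence $T_i$ which converges in the flat norm to a rectifiable cycle $T$, and is eventually homologous to $T$. The subsequence can be chosen so that, for each $x$ and almost every $r$, the restrictions to $B_r(x)$ converge as well.
\item\label{f2} If chains $T_i$ of bounded mass in $X$ converge to $T$ in the flat norm, and uniformly Lipschitz maps $f_i$ converge uniformly to $f$, then $\mathbf M(f_\#T)\le\liminf\mathbf M(f_{i\#}T_i)$.
\item\label{f3} At $\|T\|$-almost every $x$, a rectifiable chain $T$ has a unit simple tangent vector $\pm\xi$, and for every linear $L:\R^N\to\R^k$,
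\[
\lim_{r\to0}\frac{\mathbf M\big(L_\#(T\llcorner B_r(x))\big)}{\|T\|(B_r(x))}=|\langle\mathrm JL,\xi\rangle|.
\]
\end{enumerate}
The last fact holds because, up to mass $o(r^k)$, the chain agrees in $B_r(x)$ with a $C^1$ submanifold of constant multiplicity.

\begin{prop}\label{prop:transfer}
Proposition~\ref{prop:pattern} implies Theorem~\ref{thm:general}.
\end{prop}

\begin{proof}
We may assume $H_k(X;A)\ne0$. Decrease $\ep_0$ so that $C\sqrt{\ep_0}\le\kappa$ and $1+c\ep_0^2\le2e^{-k\ep_0}$. Fix $\ep\le\ep_0$, and for $\delta>0$ define
\[
g_\delta(v,v)=\big|e^{\ep\cS(x/\delta,\,T_xX)}v\big|^2,\qquad v\in T_xX.
\]
These metrics have the class and the volume form of $g$, and lie between $e^{-2\ep}g$ and $e^{2\ep}g$. We claim that
\begin{equation}\label{eq:liminf}
\liminf_{\delta\to0}\sys_k(g_\delta;A)\ge(1+c\ep^2)\sys_k(g;A).
\end{equation}
Take $\delta_i\to0$ and non-bounding cycles $T_i$ whose $g_{\delta_i}$-masses tend to the left-hand side. We may assume that $T_i\to T$ as in (\ref{f1}), so that $T$ does not bound. We may also assume that the $g_{\delta_i}$-mass measures $\mu_i$ of the $T_i$ converge weakly to a measure $\mu$.

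Let $x$ and $\xi$ be as in (\ref{f3}). Take $\eta$ from Proposition~\ref{prop:pattern} for $E=T_xX$, and apply Lemma~\ref{lem:split} to $\eta/(1+c\ep^2)$. This gives
\[
(1+c\ep^2)\av_j|\langle\mathrm J\pi_j(y),\zeta\rangle|\le\big|e^{\ep\cS(y,T_xX)}\zeta\big|
\]
for all $y$ and all simple $\zeta\in\Lambda^kT_xX$. By uniform continuity, the inequality persists with $T_{x'}X$ in place of $T_xX$, for $x'\in X\cap B_r(x)$, at the cost of a factor $1+o_r(1)$ independent of $y$.

The maps $\pi_{ji}(x')=\delta_i\pi_j(x'/\delta_i)$ are uniformly Lipschitz and converge uniformly to $L_j$. By the area formula,
\[
(1+c\ep^2)\av_j\mathbf M\big(\pi_{ji\#}(T_i\llcorner B_r(x))\big)\le(1+o_r(1))\,\mu_i(B_r(x)).
\]
By (\ref{f1}) and (\ref{f2}), for almost every $r$ the same inequality holds with $L_j,T,\mu$ in place of $\pi_{ji},T_i,\mu_i$. Divide by $\|T\|(B_r(x))$ and let $r\to0$. Since $\av_j|\langle\mathrm JL_j,\xi\rangle|\ge1$, fact (\ref{f3}) shows that $d\mu/d\|T\|\ge1+c\ep^2$ almost everywhere. Hence $\mu(X)\ge(1+c\ep^2)\mathbf M(T)$, which proves \eqref{eq:liminf}.

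Thus some $g_\delta$ gains a factor $1+c\ep^2/2$. For $t\le2\ep_0$, take $\ep=t/2$. For larger $t$, repeat the construction $\lfloor t/2\ep_0\rfloor$ times with $\ep=\ep_0$. This is possible because $c$ and $\ep_0$ do not depend on the metric.
\end{proof}

\section{Layered metrics and averages over directions}
\label{sec:av}

Fix $E\in\mathcal E$ and a $k$-plane $P\subset E$. Put $l=n-k$, and let $p$ and $q$ be the orthogonal projections onto $P$ and onto its complement $P^\perp$ in $E$. For $\nu\in E$ and a symmetric endomorphism $S$ of $E$, write
\[
a=p\nu,\qquad b=q\nu,\qquad \tau=\tr(pS),\qquad B=qSp.
\]
Matrices carry the Hilbert--Schmidt norm. When $a\ne0$, define
\begin{equation}\label{eq:Q}
Q_\nu(S)=\tau^2+2|B|^2-\frac{|2Ba-\tau b|^2}{|a|^2}.
\end{equation}
As we shall see, this quadratic form measures the second-order gain in the direction $P$ for layers normal to $\nu$. Let
\[
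\pp_\nu=\{S\in\pp:\langle S\nu,\nu\rangle=0\}.
\]

\begin{lem}\label{lem:positive}
If $k$ is admissible, the mean of $\tr(Q_\nu|\pp_\nu)$ over the unit vectors $\nu\in E$ is bounded below by a positive constant independent of $E$ and $P$.
\end{lem}

\begin{proof}
By compactness it suffices to prove positivity. We first compute $\Theta=\av_\nu\tr(Q_\nu|\pp)$. The mixed term in $|2Ba-\tau b|^2$ is odd in $b$, and $\av(|b|^2/|a|^2)=l/(k-2)$. Therefore
\[
\Theta=\Big(1-\frac l{k-2}\Big)T_1+\Big(2-\frac4k\Big)T_2,
\]
where $T_1$ and $T_2$ are the traces of $\tau^2$ and $|B|^2$ on $\pp$. Let $\Pi$ be the orthogonal projection onto $\pp$. Then $T_1=|\Pi p|^2$ and $T_2=\frac14\sum|\Pi(ef^T+fe^T)|^2$, where $e$ and $f$ run over orthonormal bases of $P$ and $P^\perp$. In case (S), $\Pi M=\frac12(M+JMJ)$. The space $\pp$ of case (R) is the orthogonal sum of those of (S) and (H). With $d=|qJp|^2\in[0,k]$, we find
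\[
\begin{array}{c|ccc}
&\text{(R)}&\text{(S)}&\text{(H)}\\ \hline
T_1&kl/n&d/2&kl/n-d/2\\
T_2&kl/2&(kl+d)/4&(kl-d)/4
\end{array}
\]

The complement of $\pp_\nu$ in $\pp$ is spanned by
\[
S_\nu=\nu\nu^T+\sigma(J\nu)(J\nu)^T-\vartheta I,
\]
where $(\sigma,\vartheta)$ is $(0,\frac1n)$, $(-1,0)$ or $(1,\frac2n)$ respectively. Put $\alpha=|p\nu|^2$, $\beta=|pJ\nu|^2$, $\gamma=\langle p\nu,J\nu\rangle$ and $f=k\vartheta-\sigma\beta$. (The terms containing $J$ are absent in case (R).) For $S=S_\nu$ we have
\begin{gather*}
\tau=\alpha-f,\qquad 2Ba-\tau b=(\alpha+f)b+2\sigma\gamma\,qJ\nu,\\
|B|^2=\alpha(1-\alpha)+\sigma^2\beta(1-\beta)-2\sigma\gamma^2 .
\end{gather*}
Using $\langle b,qJ\nu\rangle=-\gamma$, and $n=2k$ in case (H), we obtain
\begin{equation}\label{eq:scalar}
Q_\nu(S_\nu)=\alpha-\frac{f^2}\alpha-
\begin{cases}
2f(1-f)&\text{in case (R), where }f=k/n,\\
4\gamma^2/\alpha&\text{in case (S), where }f=\beta,\\
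0&\text{in case (H), where }f=1-\beta.
\end{cases}
\end{equation}
In each case $\av f=\av\alpha$, and $\alpha-f^2/\alpha\le2(\alpha-f)$. Hence $\av Q_\nu(S_\nu)\le0$, strictly in case (R). The mean in the lemma is
\[
\Theta'=\Theta-\av Q_\nu(S_\nu)/|S_\nu|^2\ \ge\ \Theta.
\]

If $k\ge4$, then $\Theta\ge T_1+(T_2-\frac l2T_1)>0$, because $T_2\ge\frac l2T_1$ and $T_2>0$ in all three cases. If $k=3$, then $\Theta=l(6-2l)/n\ge0$ in case (R), so that $\Theta'>0$. In case (S) with $k=3$ and $n=4$, we have $\Theta=\frac23T_2>0$.

There remain (S) and (H) with $k=l=3$. The operator $K=pJ|_P$ is skew, so $D=K^TK$ has eigenvalues $s,s,0$ with $0\le s\le1$, and $d=3-2s$. Thus $\Theta=-1+\frac53s$ in case (S), and $\Theta=1-\frac53s$ in case (H).

To average \eqref{eq:scalar}, replace $\nu$ by a standard Gaussian vector. This preserves the mean of a function homogeneous of degree $0$, and multiplies it by $6$ in degree $2$. Given $a$, the vector $pJ\nu$ is Gaussian with mean $Ka$ and covariance $I-D$. With $z=\langle Da,a\rangle$, the conditional means of $\beta$, $\gamma^2$ and $\beta^2$ are therefore
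\[
z+d,\qquad |a|^2-z,\qquad (z+d)^2+2+4(1-s)^2+4(1-s)z.
\]
The means of $|a|^{-2}$ and $|a|^2$ are $1$ and $3$. The ratio $z/|a|^2$ is independent of $|a|$, with first two moments $\frac23s$ and $\frac8{15}s^2$. Back on the unit sphere, this yields $\av\alpha=\frac12$, $\av\alpha^{-1}=4$, and
\[
\av\frac\beta\alpha=3-\frac43s,\qquad
\av\frac{\gamma^2}\alpha=\frac{3-2s}{18},\qquad
\av\frac{\beta^2}\alpha=\frac52-\frac{20}9s+\frac{32}{45}s^2.
\]
Since $|S_\nu|^2$ is $2$ in case (S) and $\frac43$ in case (H), we get respectively
\[
\Theta'=\tfrac13+\tfrac13s+\tfrac{16}{45}s^2\ge\tfrac13,\qquad
\Theta'=1-\tfrac43s+\tfrac8{15}s^2\ge\tfrac15.\qedhere
\]
\end{proof}

\section{Calibrations in a single ball}
\label{sec:ball}

Let $\xi$ be a unit $k$-vector spanning $P$. Decompose
\[
\Lambda^kE=\bigoplus\nolimits_j\Lambda^{k-j}P\otimes\Lambda^jP^\perp .
\]
For $\psi\in\Lambda^kE$, put $\psi_0=\langle\psi,\xi\rangle$ and let $\psi_1$ be the component with $j=1$. The endomorphisms $S$ and $B$ act on $\Lambda^kE$ as derivations, so that $S\xi=\tau\xi+B\xi$. The map $B\mapsto B\xi$ identifies $\mathrm{Hom}(P,P^\perp)$ isometrically with the summand $j=1$. We write $\|\cdot\|_*$ for the comass on $E$, that is, the maximum on unit simple vectors. In this section and the next, all constants are uniform in $E$ and $\xi$.

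\begin{lem}\label{lem:comass}
If $|\psi|$ is small enough, then
\[
\|\xi+\psi\|_*\le1+\psi_0+\tfrac12(1+C|\psi|)|\psi_1|^2.
\]
\end{lem}

\begin{proof}
A maximizing unit simple vector $\zeta$ has $\zeta_0\ge1-2|\psi|$, so it spans the graph of a small linear map $P\to P^\perp$. With $s=|\zeta_1|$, its components with $j\ge2$ are $O(s^2)$, and $\zeta_0\le1-s^2/2$. Thus
\[
\langle\xi+\psi,\zeta\rangle\le1+\psi_0+|\psi_1|s-\tfrac12(1-C|\psi|)s^2 ,
\]
and it remains to maximize over $s$.
\end{proof}

For $y\in\R^N$, let $\nu$ be its projection to $E$, so that $a$ is its projection to $P$. Let $M_1,M_2,\dots$ be a fixed orthonormal basis of $\Sym(\R^N)$, and let $\Pi_\nu$ be the orthogonal projection of that space onto $\pp_\nu$. Fix a non-zero smooth radial function $\rho$ supported in $\{|y|<\frac12\}$, and put
\begin{equation}\label{eq:S}
S(y,\theta)=\rho(y)\,|\nu|^4\sum\nolimits_j\cos(j\theta)\,\Pi_\nu M_j,\qquad\theta\in\R/2\pi\Z.
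\end{equation}
The normal to $\pp_\nu$ in $\pp$ is $\Pi(\nu\nu^T)$, whose squared norm is a constant times $|\nu|^4$. Hence $|\nu|^4\Pi_\nu$ is polynomial in $\nu$, and $S$ is smooth in $(y,\theta,E)$. Note that $S$ does not depend on $P$. We scale $\rho$ so that $|S|\le1$.

Write $Q=Q_\nu(S(y,\theta))$. Its mean over $\theta$ is
\[
\bar Q(y)=\tfrac12\rho(y)^2|\nu|^8\tr(Q_\nu|\pp_\nu).
\]
The functions $|a|^2Q$ and $|a|^2\bar Q$ are smooth. By Lemma~\ref{lem:positive},
\begin{equation}\label{eq:c0}
\int_{\R^N}\bar Q\ge c_0>0.
\end{equation}

We cut off the zone where $P$ is nearly tangent to the layers. Let $\chi$ be a fixed smooth function of $|a|^2/\ep$ with values in $[0,1]$, equal to $0$ for $|a|^2\le\ep$ and to $1$ for $|a|^2\ge2\ep$. Put
\[
u=(|a|^2+\ep)^{-1},
\]
so that $\frac12\le u\le\ep^{-1}$ when $|y|\le1$ and $\ep\le1$. Define a $(k-1)$-vector
\begin{equation}\label{eq:alpha}
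\alpha(y,\theta)=\frac{\chi}{|a|^2}\,\iota_a\Big(\ep(\tau\xi+2B\xi)+\frac{\ep^2}2(Q-\bar Q)\xi\Big).
\end{equation}
It is smooth, is supported in $\{|y|<\frac12\}$, and has mean zero in $\theta$.

\begin{lem}\label{lem:ball}
Let $\psi=e^{-\ep S}(\xi+\nu\wedge\alpha)-\xi$. There are constants $C,C_1$ such that, for $|y|\le1$ and $\ep\le1$, we have $|\alpha|+|\psi|\le C\ep\sqrt u$ and
\[
\psi_0+\tfrac12|\psi_1|^2\le-\tfrac12\ep^2\chi\bar Q+C_1\ep^3u^2.
\]
\end{lem}

\begin{proof}
On the support of $\chi$ we have $|a|^{-2}\le2u$, hence $|Q|+|\bar Q|\le Cu$. Since $\ep u\le1$, the first bound follows.

Suppose $|a|^2\le2\ep$. The $\xi$-component of $\nu\wedge\alpha$ is $\chi\big(\ep\tau+\frac12\ep^2(Q-\bar Q)\big)$. It follows that $\psi_0$, $|\psi_1|^2$ and $\ep^2\chi\bar Q$ are all $O(\ep)$. As $\ep^3u^2\ge\ep/9$, the inequality holds.

Suppose $|a|^2>2\ep$, so that $\chi=1$. Write $\nu\wedge\alpha=\ep\beta+\ep^2\gamma$ according to the two terms of \eqref{eq:alpha}. Then $|\beta|\le Cu^{1/2}$, $|\gamma|\le Cu^{3/2}$, and
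\[
\beta_0=\tau,\qquad \beta_1=2B+\frac{(\tau b-2Ba)a^T}{|a|^2},\qquad\gamma_0=\tfrac12(Q-\bar Q).
\]
For $\beta_1$ we used $b\wedge\iota_a\xi=(ba^T)\xi$ and $a\wedge\iota_a(B\xi)=(|a|^2B-Baa^T)\xi$. Expanding the exponential gives
\begin{align*}
\psi_0&=\ep^2\big(\gamma_0-\tau^2-\langle\beta_1,B\rangle+\tfrac12\tau^2+\tfrac12|B|^2\big)+O(\ep^3u^{3/2}),\\
\psi_1&=\ep(\beta_1-B)+O(\ep^2u^{3/2}).
\end{align*}
Up to $O(\ep^3u^2)$, the sum $\psi_0+\frac12|\psi_1|^2$ is therefore
\[
\ep^2\big(\gamma_0-\tfrac12\tau^2-|B|^2+\tfrac12|\beta_1-2B|^2\big)=\ep^2\big(\gamma_0-\tfrac12Q\big)=-\tfrac12\ep^2\bar Q.\qedhere
\]
\end{proof}

Fix a smooth $\tilde\rho:\R^N\to[0,1]$, supported in the open unit ball and equal to $1$ for $|y|\le\frac12$. The net gain provided by one ball is recorded by the smooth function
\begin{equation}\label{eq:w}
w_\ep(y)=\tfrac12\chi\bar Q-(C_1+1)\,\ep u^2\tilde\rho.
\end{equation}
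Let $\nabla^\perp$ denote differentiation orthogonally to $P$. Since $\nabla^\perp a=0$,
\begin{equation}\label{eq:wbounds}
|w_\ep|+|\nabla^\perp w_\ep|\le Cu,\qquad|\nabla w_\ep|\le Cu^{3/2}.
\end{equation}
Since $k\ge3$, on every affine plane $P'$ parallel to $P$ we also have
\begin{equation}\label{eq:L1}
\int_{P'}\big|w_\ep-\tfrac12\bar Q\big|\le C\int_0^{\sqrt{2\ep}}r^{k-3}dr+C\ep\int_0^\infty\frac{r^2\,dr}{(r^2+\ep)^2}\le C\sqrt\ep.
\end{equation}

\section{Calibrations for periodic packings of balls}
\label{sec:pack}

A single ball need not be favourable to every plane that meets it. We place the balls so that all large flat discs see the average gain \eqref{eq:c0}.

\begin{lem}\label{lem:pack}
There is $d_N>0$ with the following property. For every $\delta>0$ there are $R\ge1$ and a periodic set $Z\subset\R^N$, with mutual distances greater than $2$, such that
\[
\Big|\av_{y\in D}\sum\nolimits_{z\in Z}w(y-z)-d_N\int w\Big|\le\delta
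\]
for every flat $k$-disc $D$ of radius $R$ and every $1$-Lipschitz function $w$ supported in the unit ball.
\end{lem}

\begin{proof}
Take a Poisson process of intensity $1$ on $\R^N/10R\Z^N$. Keep the points that have no other point within distance $2$, and let $Z$ be their lift. This is a stationary process of intensity $d_N=\exp(-\vol B_2(0))$. The function
\[
F(y)=\sum\nolimits_zw(y-z)-d_N\int w
\]
is uniformly bounded and $1$-Lipschitz. Its value at $y$ has expectation zero, and depends only on the Poisson points within distance $3$ of $y$.

For $y_1,\dots,y_{2j}\in D$, the expectation of $F(y_1)\cdots F(y_{2j})$ thus vanishes unless each $y_i$ is within distance $6$ of another. Such tuples form a fraction $O_j(R^{-kj})$ of $D^{2j}$. By Markov's inequality, $|\av_DF|>\delta/2$ has probability $O_{j,\delta}(R^{-kj})$.

To control all pairs $(w,D)$ to within a further $\delta/2$, it suffices to test $O_\delta(1)$ functions, by the Arzel\`a--Ascoli theorem, together with $O_\delta(R^N)$ centers and $O_\delta(R^{N^2})$ directions. Choose $j>N^2+N$, and then $R$ large. All tests then succeed with positive probability.
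\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pattern}]
{\it The packing.} Put $c=d_Nc_0/8$, and fix a small $\ep_1>0$. The functions $w_{\ep_1}$ are Lipschitz uniformly in $E$ and $P$. Choose $Z$ and $R$ by Lemma~\ref{lem:pack} so that the error for these functions is at most $c$. For $\ep\le\ep_1$, let
\[
W(y)=\sum\nolimits_{z\in Z}w_\ep(y-z),\qquad \overline W(y)=\av_{v\in D}W(y-v),
\]
where $D$ is the disc of radius $R$ about $0$ in $P$. A translate of $D$ meets at most $CR^k$ of the balls $B_1(z)$. Hence \eqref{eq:L1}, applied to $\ep$ and to $\ep_1$, gives
\[
\Big|\overline W-\tfrac12d_N\int\bar Q\Big|\le c+C\sqrt{\ep_1},
\]
with $C$ independent of $Z$ and $R$. We take $\ep_1$ so small that $C\sqrt{\ep_1}\le c$. Then
\begin{equation}\label{eq:Wbar}
2c\le\overline W\le C.
\end{equation}
From now on $Z$ and $R$ are fixed, and constants may depend on them.

\smallskip
{\it Spreading the gain.} Define a periodic vector field with values in $P$ by
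\[
Y(y)=\av_{v\in D}\int_0^1W(y-sv)\,v\,ds .
\]
Its divergence along $P$ is $W-\overline W$. By \eqref{eq:wbounds}, $|\nabla Y|\le C\ep^{-3/2}$. There is a better bound for $\nabla^\perp Y$. Indeed, $Y$ is the convolution of $W$ along $P$ with a kernel supported in $D$ and bounded by $C|v|^{1-k}$. Moreover, for any $a\in P$,
\[
\int_P\frac{|v|^{1-k}\,dv}{|v-a|^2+\ep}\le2\int_P\frac{|v|^{1-k}\,dv}{|v|^2+\ep}=C\ep^{-1/2},
\]
as one sees by distinguishing whether $|v|\le|v-a|$. So \eqref{eq:wbounds} yields $|\nabla^\perp Y|\le C\ep^{-1/2}$.

Let $\sigma$ be the restriction to $E$ of the form $\ep^2(c\xi+d\iota_Y\xi)$. It has only the two components $\sigma_0$ and $\sigma_1$, and
\begin{equation}\label{eq:sigma}
\sigma_0=\ep^2(c+W-\overline W)\le\ep^2(W-c),\qquad|\sigma_1|\le C\ep^{3/2}.
\end{equation}

\smallskip
{\it The metric and the form.} Let $\mathcal A(y,\theta)=\int_0^\theta\alpha(y,\theta')\,d\theta'$, which is periodic in $\theta$. For a large $\lambda$, put $\theta_z=\lambda|y-z|^2/2$ and
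\[
\cS(y,E)=\sum_{z\in Z}S(y-z,\theta_z),\qquad
\eta=\ep^2\iota_Y\xi+\frac1\lambda\sum_{z\in Z}\mathcal A(y-z,\theta_z).
\]
In each sum the terms have disjoint supports. By Lemma~\ref{lem:ball} and the bound on $\nabla Y$, we have $|\nabla\eta|\le C\sqrt\ep+O_\ep(\lambda^{-1})$. The restriction of $(1+c\ep^2)\xi+d\eta$ to $E$ is
\[
\phi+O_\ep(\lambda^{-1}),\qquad\text{where }\ \phi=\xi+\nu\wedge\alpha+\sigma .
\]
Here and below, the objects of section~\ref{sec:ball} are evaluated at $(y-z,\theta_z)$ if $|y-z|\le\frac12$ for some $z$. Elsewhere $S$ and $\alpha$ are zero. We claim that, for small $\ep$,
\begin{equation}\label{eq:final}
\|e^{-\ep S}\phi\|_*\le1-\tfrac12c\ep^2 .
\end{equation}
Granting this, a large $\lambda=\lambda(\ep)$ gives both \eqref{eq:cal} and the bound on $\nabla\eta$. The same $\lambda$ serves for all $E$ and $\xi$, so $\cS$ does not depend on $\xi$.

\smallskip
{\it Proof of \eqref{eq:final}.} If $\dist(y,Z)>\frac12$, then $W\le0$ and $|\sigma|=O(\ep)$. Lemma~\ref{lem:comass} and \eqref{eq:sigma} give $\|\phi\|_*\le1-c\ep^2+C\ep^3$.

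Now let $|y-z|\le\frac12$. By \eqref{eq:wbounds}, \eqref{eq:Wbar} and \eqref{eq:sigma},
\[
|\sigma|\le C(\ep^2u+\ep^{3/2})\le C\ep\sqrt u\le C\sqrt\ep.
\]
We apply Lemma~\ref{lem:comass} to $\psi+e^{-\ep S}\sigma$, with $\psi$ as in Lemma~\ref{lem:ball}. The cubic term is $O(\ep^3u^{3/2})$. Apart from $\sigma_0$, the terms involving $\sigma$ are $O(\ep\sqrt u\,|\sigma|)$. Hence
\[
\|e^{-\ep S}\phi\|_*\le1+\psi_0+\tfrac12|\psi_1|^2+\sigma_0+C\big(\ep^3u^{3/2}+\ep^{5/2}u^{1/2}\big).
\]
Put $x=\ep u^2$. The last bracket equals $\ep^{9/4}(x^{3/4}+x^{1/4})$, which is at most $2\ep^{9/4}(1+x)$. By Lemma~\ref{lem:ball} and \eqref{eq:w}, $\psi_0+\frac12|\psi_1|^2\le-\ep^2(W+x)$. Together with \eqref{eq:sigma}, this gives
\[
\|e^{-\ep S}\phi\|_*\le1-\ep^2(c+x)+C\ep^{9/4}(1+x),
\]
and \eqref{eq:final} follows for small $\ep$.
\end{proof}

In view of Proposition~\ref{prop:transfer}, Theorems~\ref{thm:general} and~\ref{thm:main} are proved.

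\section{A local maximum on $\RP^4$}
\label{sec:four}

By Crofton's formula, the projective planes realize $\sys_2(g_0;\Z_2)=2\pi$, see \cite{Ber}. Since $\vol(g_0)=4\pi^2/3$, equality holds in Theorem~\ref{thm:four} for $g_0$.

We lift tensors and maps to $S^4\subset\R^5$ when convenient, and write $\|\cdot\|$ for the $L^2$ norm. A symmetric $2$-tensor has an orthogonal decomposition
\[
h=h^\circ+\mathcal L_Yg_0,
\]
with $h^\circ$ divergence-free and $Y$ orthogonal to the Killing fields \cite{BE}. By ellipticity, $\|Y\|_{W^{1,r}}\le C_r\|h\|_{L^r}$ for $1<r<\infty$. The map $h\mapsto h^\circ$ is a pseudodifferential operator of order $0$, whose principal symbol at $\nu$ is the orthogonal projection $S\mapsto S|_{\nu^\perp}$.

The first step is to find coordinates in which the perturbation is still uniformly small, but is not mostly a Lie derivative. We use the rigidity theorem of Friesecke, James and M\"uller \cite[Theorem~3.1]{FJM}: on a bounded Lipschitz domain in $\R^5$, each $W^{1,2}$ map $f$ to $\R^5$ admits $R\in SO(5)$ with
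\[
\|\nabla f-R\|\le C\|\dist(\nabla f,SO(5))\|.
\]
The constant is uniform over domains that are uniformly bi-Lipschitz equivalent after scaling. The proof below is a variant of the usual Lipschitz truncation.

\begin{lem}\label{lem:gauge}
Let $|g-g_0|\le t$ on $\RP^4$, with $t$ small, and let $\delta>0$. There is a bi-Lipschitz homeomorphism $\Phi$ of $\RP^4$ such that the measurable tensor $h=\Phi_*g-g_0$ satisfies
\[
\|h\|_{L^\infty}\le Ct,\qquad\|h\|\le C(\|h^\circ\|+\delta),
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
For an odd map $\Psi\in W^{1,2}(S^4,S^4)$, let $D_g\Psi$ be the pointwise distance from $d\Psi$ to the orientation-preserving linear isometries from $g$ to $g_0$. Put $I(\Psi)=\int(D_g\Psi)^2\,d\!\vol_g$ and $e=\inf I$.

On a ball $B$ of radius $r\le1$, there is $R\in SO(5)$ with
\begin{equation}\label{eq:rigid}
\av_B\big(|d\Psi-dR|^2+r^{-2}|\Psi-R|^2\big)\le Cs^2,\qquad s^2=\av_B(D_{g_0}\Psi)^2.
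\end{equation}
To see this, apply the rigidity theorem to the $1$-homogeneous extension of $\Psi$, on a shell of thickness $r/2$ over $B$. This gives the bound on the derivative, and the radial derivative shows that $\Psi-R$ is $O(s)$ in quadratic mean. By Poincar\'e's inequality, $\Psi-R$ is within $O(rs)$ of a constant in quadratic mean. Choose a point $x_0\in B$ at which both of these bounds hold. Changing $R$ by $O(s)$ so that $Rx_0=\Psi(x_0)$ gives \eqref{eq:rigid}.

Choose $\Psi$ with $I(\Psi)\le e+\delta^2$ and $I(\Psi)\le I(\mathrm{id})\le Ct^2$. Let $U$ be the open set where the uncentered maximal function of $(D_{g_0}\Psi)^2$ exceeds $(Kt)^2$, for a large constant $K$. Since $D_{g_0}\Psi\le C(D_g\Psi+t)$, the maximal inequality gives
\[
(Kt)^2\vol(U)\le C\int_{D_{g_0}\Psi>Kt/2}(D_{g_0}\Psi)^2\le C\,I(\Psi).
\]
In particular $U$ has small volume. We now fix $K$.

Take a Whitney cover of $U$ by balls $B_j$ of radii $r_j$, with a partition of unity $\varphi_j$, both symmetric under the antipodal map. A fixed dilate of $B_j$ contains the neighbouring balls and meets the complement of $U$. On that dilate, \eqref{eq:rigid} provides a rotation $R_j$ with $s\le Kt$. We use the same rotation for antipodal balls. For neighbouring balls we get $|R_i-R_j|\le Ct$, and $|R_ix-R_jx|\le Ctr_j$ for $x\in B_j$. Let $\Phi$ be the radial projection to $S^4$ of
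\[
\Psi+\sum\nolimits_j\varphi_j(R_j-\Psi).
\]
The series converges in $W^{1,2}$ by \eqref{eq:rigid}. We have $d\Phi=d\Psi$ almost everywhere outside $U$, and $|\Phi-R_j|+|d\Phi-dR_j|\le Ct$ on $B_j$. Therefore $D_{g_0}\Phi\le Ct$ almost everywhere, and
\[
I(\Phi)\le I(\Psi)+Ct^2\vol(U)\le C(e+\delta^2).
\]
In particular $\Phi$ is $2$-Lipschitz. By \eqref{eq:rigid} applied to $\Phi$, it is then uniformly within $r/10$ of a rotation on each ball of radius $r\le1$, if $t$ is small. So $\Phi$ is locally bi-Lipschitz, hence a covering, hence a homeomorphism of $S^4$. It is odd, and we obtain $\|h\|_{L^\infty}\le Ct$ and $\|h\|^2\le C(e+\delta^2)$.

Finally, write $h=h^\circ+\mathcal L_Yg_0$ and put $F(x)=(x+Y)/|x+Y|$. Linearizing the distance to the isometries gives
\[
D_{g_0+h}F\le C\big(|h^\circ|+|h|^2+|Y|^2+|\nabla Y|^2\big).
\]
Thus $e\le I(F\circ\Phi)\le C\|h^\circ\|^2+C\|h\|_{L^4}^4\le C\|h^\circ\|^2+Ct^2\|h\|^2$. For small $t$ the last term can be absorbed.
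\end{proof}

For a projective plane $\Sigma\subset\RP^4$, let $\mathcal Rh(\Sigma)$ be the mean over $\Sigma$ of the trace of $h|_{T\Sigma}$. The operator $\mathcal R$ is bounded on $L^2$ and $SO(5)$-equivariant. It annihilates Lie derivatives of $g_0$, because the planes are minimal.

\begin{lem}\label{lem:radon}
If $h\in L^2$ and $\mathcal Rh=0$, then $h^\circ=0$.
\end{lem}

\begin{proof}
We use Frobenius reciprocity and the branching rule from $SO(5)$ to $SO(4)$, see \cite[Ch.~IX]{Kn}. On $S^4$, the functions contain the highest weights $(j,0)$, the vector fields contain the $(j,i)$ with $j\ge1\ge i$, and the trace-free symmetric tensors contain the $(j,i)$ with $j\ge2\ge i$, each once. The Killing fields have weight $(1,1)$. Hence the symmetric tensors modulo Lie derivatives contain only the weights $(j,0)$, $j\neq1$, and $(j,2)$, each once. Those which descend to $\RP^4$ have $j$ even.

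With $z_1=x_1+ix_4$ and $z_2=x_2+ix_5$, highest weight vectors of these weights are
\[
z_1^j\,g_0\qquad\text{and}\qquad z_1^{j-2}(z_1\,dz_2-z_2\,dz_1)^2 .
\]
On the plane $x_4=x_5=0$ their traces are $2x_1^j$ and $x_1^{j-2}(x_1^2+x_2^2)$, which have positive means. So the kernel of $\mathcal R$, a closed invariant subspace, contains none of the summands.
\end{proof}

We next bend pencils of planes. The planes through a projective line $\ell$ foliate its complement, and are the fibres of a projection to $\RP^2$. Let $P$ be their tangent plane field, with orthogonal projection $p$, and put $\tau=\tr(h|_P)$. Let $\rho$ now denote the Jacobian of the projection to $\RP^2$, scaled to have mean $1$.

\begin{lem}\label{lem:test}
Let $h$ be as in Lemma~\ref{lem:gauge}. Let $w\in W^{1,5}$ be a uniformly small vector field, supported at distance more than $\frac14$ from $\ell$. Put $V=|h|+|w|+|\nabla w|$. There is an absolute constant $C_2$ such that
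\begin{multline*}
\frac{\sys_2(g;\Z_2)}{2\pi}-1\le\av\Big(\tfrac12\rho\tau+\tfrac12\rho\tau\dv w+C_2|\nabla_Pw|^2\Big)\\
+C_2\av\big(\rho|h|^2+|w|^2+|w||\nabla w|+V^3+V^4\big).
\end{multline*}
\end{lem}

\begin{proof}
By approximation we may assume $w$ smooth. Put $F(x)=(x+w)/|x+w|$. For almost every plane $\Sigma\supset\ell$, the surface $F^{-1}(\Sigma)$ is smooth and non-zero in homology modulo $2$, and its $(g_0+h)$-area is the $g$-mass of its image under $\Phi^{-1}$.

On the sphere, let $\xi$ be the unit $2$-vector of $P$. The form $\varpi=\iota_{\rho\xi}\vol_{g_0}$ is closed, being a constant multiple of the pullback of the area form of $S^2$. Define $\Omega$ by $F^*\varpi-\varpi=\iota_\Omega\vol_{g_0}$. By the coarea formula, the mean area of our surfaces is $2\pi\av|\rho\xi+\Omega|_{g_0+h}$. Now
\[
\Omega=\rho(\dv w)\xi+O\big(|\nabla_Pw|+|w|+V^2\big).
\]
Let $\Omega_0=\langle\Omega,\xi\rangle$ and $\Omega^\perp=\Omega-\Omega_0\xi$. Since $\rho$ is bounded above and below on the support of $w$, Taylor's formula gives
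\[
|\rho\xi+\Omega|_{g_0+h}\le(\rho+\Omega_0)(1+\tfrac12\tau)+C\big(\rho|h|^2+|\Omega^\perp|^2+V^3+V^4\big).
\]
Only $\av\Omega_0$ is not yet of the required form. The homotopy formula gives $F^*\varpi-\varpi=d\beta$, where $\beta=\iota_w\varpi+O(|w|^2+|w||\nabla w|)$. By Stokes' theorem, $\int\Omega_0=\pm\int d\xi\wedge\beta$. The form $d\xi\wedge\iota_w\varpi$ is proportional to the mean curvature of the leaves, and so vanishes. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Suppose that the theorem fails. After rescaling, there are metrics $g_i\to g_0$ in $C^0$, with the volume of $g_0$ and with systoles greater than $2\pi$. Let $h_i$ be given by Lemma~\ref{lem:gauge}. Equality of the volumes gives
\begin{equation}\label{eq:trace}
|\av\tr h_i|\le C\|h_i\|^2 .
\end{equation}
The means of $\rho$ and $\rho\tau$ over all lines $\ell$ are $1$ and $\frac12\tr h_i$. So Lemma~\ref{lem:test} with $w=0$ bounds $\|h_i\|$ below by a positive number independent of $\delta$. Taking $\delta$ small for each $i$, we obtain
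\begin{equation}\label{eq:hi}
\|h_i\|_{L^\infty}\to0,\qquad 0<\|h_i\|\le C_3\|h_i^\circ\| .
\end{equation}
We may assume that $h_i/\|h_i\|$ converges weakly in $L^2$ to some $h_\infty$.

\smallskip
{\it Low frequencies.} Let $\varphi$ be a smooth probability density on the space of planes. Averaging their areas against $\varphi$ gives
\[
0<\tfrac12\int\varphi\,\mathcal Rh_i+C_\varphi\|h_i\|^2 .
\]
Hence $\mathcal Rh_\infty\ge0$. By \eqref{eq:trace} this function has mean zero, so it vanishes, and $h_\infty^\circ=0$ by Lemma~\ref{lem:radon}.

Put $h_i'=h_i-e^{-s_i\nabla^*\nabla}h_i$, where $s_i\to0$ so slowly that $(h_i-h_i')/\|h_i\|$ converges strongly to $h_\infty$. Then $h_i'/\|h_i\|\to0$ weakly, and $\|h_i'\|_{L^r}\le2\|h_i\|_{L^r}$ for all $r$. Moreover $\|(h_i')^\circ-h_i^\circ\|=o(\|h_i\|)$.

\smallskip
{\it High frequencies.} Fix $\ell$, and a non-zero cutoff $0\le\chi\le1$ supported at distance more than $\frac14$ from $\ell$. For $\kappa>0$, choose a pseudodifferential operator $\mathcal W$ of order $-1$ on $\RP^4$, from symmetric tensors to vector fields supported in that region, with principal symbol
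\[
S\longmapsto\frac{\sqrt{-1}\,\chi\rho\,\tr(S|_P)}{4C_2\,(|p\nu|^2+\kappa|\nu|^2)}\;\nu .
\]
Substitute $w=\mathcal Wh$ in $\int\big(\frac12\rho\tau\dv w+C_2|\nabla_Pw|^2\big)$. The result is a quadratic form in $h$ of order $0$. For $|\nu|=1$, its principal symbol is at most
\[
-\frac{\chi\rho^2\tr(S|_P)^2}{16C_2(|p\nu|^2+\kappa)} .
\]
Move $\ell$ and $\mathcal W$ by $SO(5)$ and average. We obtain a quadratic form $\mathcal Q$ whose principal symbol is at most
\[
-c'\int\frac{\tr(S|_P)^2}{|p\nu|^2+\kappa}\,dP .
\]
The integral is over all $2$-planes in the tangent space, and $c'>0$ is independent of $\kappa$.

The planes $P\subset\nu^\perp$ form a submanifold of codimension $2$, and $|p\nu|$ is comparable to the distance from it. If $S|_{\nu^\perp}\ne0$, then $\tr(S|_P)\neq0$ for some such plane, and the integral increases to infinity as $\kappa\to0$. Fix $\Lambda>0$. By compactness of the unit sphere of tensors $S$, we can choose $\kappa$ so that the symbol is at most $|S|^2-\Lambda\big|S|_{\nu^\perp}\big|^2$. G\aa rding's inequality \cite{T} then gives
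\begin{equation}\label{eq:garding}
\mathcal Q(h_i')\le2\|h_i'\|^2-\Lambda\|(h_i')^\circ\|^2+o(\|h_i\|^2),
\end{equation}
since the remainder is compact and $h_i'/\|h_i\|\to0$ weakly.

Apply Lemma~\ref{lem:test} to $h_i$ and $w_i=\mathcal Wh_i'$, and average over $SO(5)$. The operator $\mathcal W$ is bounded from $L^r$ to $W^{1,r}$ for $1<r<\infty$ \cite{T}. Hence $w_i\to0$ uniformly, and $\av(V^3+V^4)=o(\|h_i\|^2)$ by \eqref{eq:hi}. Also $w_i/\|h_i\|$ tends to zero weakly in $W^{1,2}$ and strongly in $L^2$. So the terms containing $|w_i|$ are $o(\|h_i\|^2)$, and so is the error made in replacing $h_i$ by $h_i'$ in the term $\rho\tau\dv w_i$. From \eqref{eq:trace} and \eqref{eq:garding} we conclude that
\[
0\le C\|h_i\|^2-\Lambda\|h_i^\circ\|^2+o(\|h_i\|^2),
\]
with $C$ independent of $\Lambda$. For $\Lambda>CC_3^2$ this contradicts \eqref{eq:hi}.
\end{proof}

\end{document}
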